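\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{mainthm}{Theorem \ref{Main}}
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\renewcommand{\qedsymbol}{$\diamondsuit$}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\fs}{\mathfrak s}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\SU}{SU}
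\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\adj}{adj}
\title{{\bf The Zilber--Pink Conjecture for Families of Superelliptic Jacobians}\footnote{{\it keywords}: superelliptic curves, Mumford--Tate groups, isogenies, unlikely intersections}
\footnote{{\it MSC subject class}: 11G18, 14H40, 14G22}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $f$ be a complex polynomial of degree $m\geq 3$, and $J_f$ the new part of the Jacobian of the curve $y^n=f(x)$. Suppose that $n$ is divisible by a square larger than a constant depending only on $m$. In this paper we prove that $J_f$ is Hodge generic for \emph{every} $f$ with distinct non-zero critical values and no affine symmetry, and that the same holds for any product of such Abelian varieties attached to pairwise inequivalent polynomials. This proves the Zilber--Pink conjecture, in Pink's form, for these $(m-2)$-dimensional families and for all their powers. We also obtain a Torelli theorem up to isogeny: each such $f$ is determined by the isogeny class of $J_f$, up to scaling and affine change of variable.
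\end{abstract}

\section{Introduction}

A very general member of a family of Abelian varieties carries no more Hodge classes than the family itself. The remaining members form the Hodge locus, a countable union of proper subvarieties whose isolated points are notoriously hard to control. In this paper we determine the Hodge locus completely, isolated points included, for certain families of arbitrarily large dimension defined over $\Q$, and for all of their powers.

The families are the following. Let $n>m\geq3$, and put $\zeta=e^{2\pi i/n}$ and $F=\Q(\zeta)$, with real subfield $F^+$. For a squarefree $f\in\C[x]$ of degree $m$, let $C_f$ be the smooth projective model of
$$y^n=f(x),$$
with the automorphism $\delta(x,y)=(x,\zeta^{-1}y)$. The \emph{new part} $J_f$ is the largest Abelian subvariety of $\Jac(C_f)$ on which $\delta$ satisfies the $n$-th cyclotomic polynomial. Then $V_f:=H^1(J_f,\Q)$ is an $F$-vector space of dimension $m-1$, with $\zeta$ acting as $\delta^*$, and the polarization gives it a Hermitian form.

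We call $f$ \emph{Morse} if it has $m-1$ distinct critical values, all non-zero. We call $f$ and $g$ \emph{equivalent}, and write $f\sim g$, if $g$ is a constant multiple of $f\circ\phi$ for some affine automorphism $\phi$ of the line; in that case $J_f\cong J_g$. We call $f$ \emph{asymmetric} if $f\circ\phi$ is a multiple of $f$ only when $\phi$ is the identity. The asymmetric Morse polynomials form a dense Zariski open set $\cP$ in the space of polynomials of degree $m$, and their equivalence classes depend on $m-2$ parameters. For instance, $x^m-mx+b$ lies in $\cP$ whenever $b\neq0$ and $b^{m-1}\neq(m-1)^{m-1}$.

Recall that a point of a family is \emph{Hodge generic} if the Mumford--Tate group of its fiber equals that of a very general fiber. We shall prove:

\begin{thm}\label{Main}
For every $m\geq3$ there is a constant $c(m)$ with the following property. Suppose that $n$ is divisible by a square larger than $c(m)$. Let $N\geq1$, and let $f_1,\dots,f_N\in\cP$ be pairwise inequivalent. Then $(f_1,\dots,f_N)$ is a Hodge generic point of $\cP^N$, and the Mumford--Tate group of $J_{f_1}\times\dots\times J_{f_N}$ has derived group
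$$\prod_{i=1}^N\Res_{F^+/\Q}\SU(V_{f_i}).$$
In particular, for all $f,g\in\cP$ we have $\End(J_f)=\Z[\zeta]$, and $J_f$ is isogenous to $J_g$ only if $f\sim g$.
\end{thm}

The essential point is that $c(m)$ does not depend on the polynomials. We may therefore fix $n$ and let the $f_i$ vary, which is the setting of the Zilber--Pink conjecture. We state the conjecture in the form given by Pink; see \cite{bku} for other forms.

\begin{conj}[Zilber--Pink, \cite{pink}]\label{ZP}
Let $Y$ be an irreducible closed subvariety of a Shimura variety, and $S$ the smallest special subvariety containing $Y$. Then the points of $Y$ lying on special subvarieties of $S$ of codimension greater than $\dim Y$ are not Zariski dense in $Y$.
\end{conj}

Let $\cA$ be the moduli space of polarized Abelian varieties with the dimension and polarization type of $J_f$, and let $\iota:\cP^N\to\cA^N$ be the moduli map. For a partition $\pi$ of $\{1,\dots,N\}$, let $\Delta_\pi\subset\cP^N$ be the locus where $f_i\sim f_k$ for all $i,k$ in the same block.

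\begin{thm}\label{ZPThm}
Let $n$ be as in Theorem~\ref{Main}, and $N\geq1$.
\begin{itemize}
\item[(a)] The preimage under $\iota$ of any special subvariety of $\cA^N$ is a union of sets $\Delta_\pi$.
\item[(b)] Let $Y$ be the Zariski closure of the image of any irreducible subvariety of $\cP^N$. Then the points of $Y$ lying on special subvarieties that do not contain $Y$ are not Zariski dense in $Y$. In particular, Conjecture~\ref{ZP} holds for $Y$.
\end{itemize}
\end{thm}

\begin{remark}
For subvarieties defined over $\overline\Q$, progress on Conjecture~\ref{ZP} has mostly concerned curves. We mention the asymmetric curves in $Y(1)^N$ of Habegger and Pila \cite{hp}, the results of Daw and Orr on curves with multiplicative degeneration \cite{do}, and the recent preprint \cite{oa} on curves in the moduli space of Abelian surfaces. We know of no earlier non-special family over $\overline\Q$ for which the conjecture was proved for all powers.
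\end{remark}

\begin{remark}
When $n$ is a prime power and $f$ has a large Galois group, such as $S_m$, over a field containing its coefficients, the endomorphisms of $J_f$ were studied by Zarhin \cite{z1}, and its Hodge group by Xue and Zarhin \cite{xz,xue}. Zarhin also gave Galois-theoretic criteria for two such Jacobians to be non-isogenous \cite{z2}. These are the closest predecessors of Theorem~\ref{Main}. Their hypotheses are arithmetic, and fail on a Zariski dense set of polynomials. Dolce and Tropeano \cite{dt} bound the multiplicity of a fixed Abelian variety in the Jacobians of Abelian covers with a fixed branch locus; here the branch locus moves.
\end{remark}

\begin{remark}
Torelli theorems up to isogeny are known for very general curves, by Bardelli and Pirola \cite{bp} and by Marcucci, Naranjo and Pirola \cite{mnp}. Orr \cite{orr} showed that a curve in the moduli space of principally polarized Abelian varieties which is not weakly special meets each isogeny class in a finite set. By Theorem~\ref{Main}, the family $\iota(\cP)\subset\cA$ meets each isogeny class at most once.
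\end{remark}

\begin{remark}
The square factor of $n$ is used in an essential way, and we prove nothing for squarefree $n$. The constant $c(m)$ comes from the Hilbert basis theorem, and we do not make it explicit.
\end{remark}

The proof is $p$-adic. A homomorphism of Jacobians respects both the Hodge filtration and a rational structure of crystalline origin, a principle also used in \cite{mp} to study jumping loci. Each Hodge condition holds on the eigenspaces of $\delta$ indexed by a certain interval. In Section~2 we show that a Galois automorphism translates these indices, and we write its action down explicitly. In Section~3 we deduce that each Hodge condition persists beyond its interval, and that this leaves room only for the obvious homomorphisms. Section~4 passes from homomorphisms to Mumford--Tate groups.

We shall use the following standard description of the cohomology. Put $r=m-1$. For an integer $a$ prime to $n$, let $V_{f,a}$ be the $\zeta^a$-eigenspace of $\delta^*$ in $H^1_{\dR}(C_f)$; thus $V_f\otimes\C=\bigoplus_{a\in(\Z/n)^*}V_{f,a}$. For $0<a<n$, a count of orders at the points above $f=0$ and $x=\infty$ shows that the holomorphic forms in $V_{f,a}$ have the basis
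\begin{equation}\label{Hodge}
x^iy^{-a}\,dx,\qquad 0\leq i<d_a:=\lfloor ma/n\rfloor .
\end{equation}
Hence $\dim V_{f,a}=d_a+d_{n-a}=r$. The zeros and poles of $y$ are fixed by $\delta^m$, so removing them from $C_f$ does not change $V_{f,a}$. Let $E$ be the space of polynomials of degree less than $r$, with basis $1,x,\dots,x^{r-1}$. For \emph{every} integer $a$ prime to $n$ we then have a linear map
$$\varepsilon_a:E\longrightarrow V_{f,a},\qquad P\longmapsto[P\,y^{-a}dx].$$
It depends on $a$ itself, and not only on $a$ modulo $n$.

\begin{defn}
In Sections~2 and~3, $Q=p^e$ is a prime power with $Q^2\mid n$, and $q:=n/Q$. We say that $Q$ is \emph{large} if it exceeds a bound depending only on $m$, and we assume this throughout. We identify $\C$ with $\C_p$ by a field isomorphism, write $|\cdot|$ for the $p$-adic absolute value with $|p|=1/p$, and fix $t\in\C_p$ with $t^3=Q$.
\end{defn}

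Note that $q$ and $n$ have the same prime factors, and that $n\mid q^2$. Also $|t|=p^{-e/3}$, and $e(p-1)$ tends to infinity with $Q$. So for any fixed $c$,
\begin{equation}\label{small}
|t|<p^{-c/(p-1)}\quad\text{for all sufficiently large prime powers }Q.
\end{equation}

\section{Galois Action near the Critical Points}

In this section we show that, for $a\equiv1 \pmod q$, the space $V_{f,a}$ can be computed on small $p$-adic discs around the critical points of $f$. Over these discs the curve splits into $Q$ sheets. Restriction to one sheet identifies all these eigenspaces with a single space, on which the Galois action is easy to follow.

Put $\rho=Qt$. For each critical point $z$ of $f$, let $D$ be the largest closed disc containing $z$ on which $|f/f(z)-1|\leq|\rho|$. Two such discs are equal or disjoint, by maximality. On each disc $D$ choose one critical point $z$, and a coordinate $\xi$ proportional to $x-z$ that identifies $D$ with the unit disc. Then
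$$f=f(z)\,(1+\rho h(\xi)),\qquad h(0)=0,\quad \|h\|=1,$$
where $\|\cdot\|=\|\cdot\|_D$ is the Gauss norm. Let $\nu_D$ be the number of zeros of $f'$ in $D$, counted with multiplicity, so that $\sum_D\nu_D=r$.

By (\ref{small}), the series
$$w:=(1+\rho h)^{1/Q}=\sum_{l\geq0}\frac{t^l}{l!}\,h^l\prod_{0\leq k<l}(1-kQ)$$
converges on a disc slightly larger than $D$. Choose $y_D$ with $y_D^n=f(z)$, and let
$$Y_D:=\{(x,y): x\in D,\ y^q=y_D^q\,w\}.$$
This is an open affinoid in $C_f$, stable under $\delta^Q$. We give it its overconvergent structure. Let $L_D$ be the $\zeta^Q$-eigenspace of $\delta^Q$ in $H^1_{\dR}(Y_D)$, and put $L_f:=\bigoplus_DL_D$. For every $a\equiv1\pmod q$, restriction gives a map
$$\res_a:V_{f,a}\longrightarrow L_f .$$

Let $\cO^\dagger$ be the ring of overconvergent functions on $D$. For any such $a$, the $\zeta^Q$-eigenfunctions on $Y_D$ form the module $\cO^\dagger y^{-a}$, and
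$$d\bigl(G\,(1+\rho h)\,y^{-a}\bigr)=(\nabla_aG)\,y^{-a}d\xi,\qquad
\nabla_aG:=(1+\rho h)G'+\Bigl(1-\frac an\Bigr)\rho h'G .$$
Thus $L_D\cong\cO^\dagger/\nabla_a\cO^\dagger$. We have $|1-a/n|\geq Q^2$, $|\rho|=Q^{-4/3}$ and $\|h'\|\geq1/m$. So for $Q\geq m^3$,
\begin{equation}\label{big}
\|(1-a/n)\rho h'\|\geq Q^{1/3}>1 .
\end{equation}
As in Dwork's theory \cite{dw}, we may therefore treat $\nabla_a$ as a perturbation of a multiplication operator.

\begin{lemma}\label{Div}
Let $\cO$ be either $\cO^\dagger$ or the Tate algebra of $D$. Then
$$\cO=\C_p[\xi]_{\deg<\nu_D}\oplus\nabla_a\cO .$$
In particular, $\dim L_f=r$.
\end{lemma}

\begin{proof}
Put $H=(1-a/n)\rho h'$. By Weierstrass division, each element of the Tate algebra is uniquely of the form $R+HG$ with $\deg R<\nu_D$, and its norm is $\max(\|R\|,\|H\|\,\|G\|)$. Since $\|(1+\rho h)G'\|\leq\|G\|$ and $\|H\|>1$, the map $(R,G)\mapsto R+\nabla_aG$ is also bijective. The same argument applies on every slightly larger disc, and passing to the union gives the result for $\cO^\dagger$.
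\end{proof}

\begin{prop}\label{Loc}
For every integer $a\equiv1\pmod q$, the maps $\varepsilon_a$ and $\res_a$ are isomorphisms.
\end{prop}

\begin{proof}
All three spaces have dimension $r$, so it is enough to show that $\res_a\circ\,\varepsilon_a$ is injective. Let $0\neq P\in E$. Write $P/f'=\sum_D\psi_D$, where the rational function $\psi_D$ has its poles in $D$ and vanishes at infinity. In the coordinate of $D$ we have $\psi_D=R/W$, where $W$ is monic with all its roots in the unit disc and $\deg R<\deg W$. Two facts follow. First, $|\psi_D|\leq\|R\|=\|\psi_D\|_D$ at every point outside $D$. Second, division by $W$ gives $\|\psi_D-G\|_D\geq\|\psi_D\|_D$ for every $G$ analytic on $D$.

Now choose $D$ with $\|\psi_D\|_D$ maximal. The first fact gives $\|P\|_D\leq\|f'\psi_D\|_D$. The other $\psi_{D'}$ are analytic on $D$, so the second fact gives
$$\|P-f'G\|_D\geq\|f'\psi_D\|_D\geq\|P\|_D\qquad\text{for all $G$ analytic on $D$}.$$
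Suppose that $P=\nabla_aG$ on $D$. By (\ref{big}), the difference $P-(1-a/n)\rho h'G=(1+\rho h)G'$ has norm less than $\|P\|_D$. As $h'$ is a constant multiple of $f'$, this is a contradiction. Hence $P$ has non-zero image in $L_D$.
\end{proof}

The Galois action comes from the following theorem of Colmez and Nizio\l, which is our only input from $p$-adic Hodge theory. Let $K_0$ be the maximal unramified extension of $\Q_p$.

\begin{thm}[{\cite[\S1.1 and \S4]{cn}}]\label{HK}
To each smooth dagger variety $Y$ over $\C_p$ that is proper or affinoid there is attached a finite-dimensional $K_0$-vector space $H^1_{\HK}(Y)$, with an isomorphism
$$H^1_{\HK}(Y)\otimes_{K_0}\C_p\cong H^1_{\dR}(Y).$$
The space and the isomorphism are functorial in $Y$.
\end{thm}

The integer $1+q$ is prime to $n$ and is $1$ modulo the prime-to-$p$ part of $n$. So we may fix a continuous automorphism $\gamma$ of $\C_p$ over $K_0$ with $\gamma(\zeta)=\zeta^{1+q}$. Since $n\mid q^2$,
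$$\gamma^j(\zeta)=\zeta^{1+jq}\quad(j\in\Z),\qquad\gamma(\zeta^Q)=\zeta^Q .$$
Let $\gamma$ act on each $H^1_{\dR}(Y)$ as $1\otimes\gamma$. This action is semilinear and commutes with all pull-back maps. The eigenspace $L_D$ is defined over $K_0(\zeta^Q)$, so it has a basis of vectors fixed by $\gamma$. We choose such a basis for each $D$.

\begin{defn}
For $j\in\Z$ and $a=1+jq$, let $\Psi_f(j)\in\GL_r(\C_p)$ be the matrix of $\res_a\circ\,\varepsilon_a:E\to L_f$.

For two squarefree polynomials $f,g$ of degree $m$, let $\Hom_F(V_f,V_g)$ denote the space of $F$-linear morphisms of Hodge structures. For $\alpha$ in this space, let $X_\alpha(j)$ be the matrix of $\varepsilon_a^{-1}\circ\alpha\circ\varepsilon_a:E\to E$.
\end{defn}

\begin{thm}\label{Gal}
For each $\alpha\in\Hom_F(V_f,V_g)$ there is a matrix $M$ such that
$$X_\alpha(j)=\Psi_g(j)^{-1}\,\gamma^j(M)\,\Psi_f(j)\qquad\text{for all }j\in\Z .$$
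\end{thm}

\begin{proof}
Extend $\alpha$ by zero on the other isotypic components of $H^1(C_f,\Q)$. A non-zero integer multiple of this map is induced by a homomorphism $\Jac(C_g)\to\Jac(C_f)$. Applying Theorem~\ref{HK} to this homomorphism and to the Abel--Jacobi maps, we see that $\alpha$ commutes with $\gamma$ on de Rham cohomology. So does restriction to each $Y_D$. Finally, $\gamma^j$ commutes with $\delta^*$, and so carries $V_{f,1}$ onto $V_{f,1+jq}$, and likewise for $g$. Hence, for $a=1+jq$,
$$\res_a\circ\,\alpha\circ\res_a^{-1}=\gamma^j\circ(\res_1\circ\,\alpha\circ\res_1^{-1})\circ\gamma^{-j}$$
as maps $L_f\to L_g$. Our bases are fixed by $\gamma$, so we may take for $M$ the matrix of $\res_1\circ\,\alpha\circ\res_1^{-1}$.
\end{proof}

\section{Rigidity}

We know nothing about the matrix $M$ in Theorem~\ref{Gal}. However, the entries of $\Psi_f(j)$ belong to a class of functions of $j$ that have only boundedly many consecutive zeros, unless they vanish from then on. We first prove this, uniformly in $f$, $n$ and $Q$. We then show that it suffices to propagate linear relations involving $\gamma^j(M)$, and use the result to bound $\Hom_F(V_f,V_g)$.

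\subsection{A Uniform Zero Estimate}

A \emph{Hurwitz series} is a formal series $\sum_{l\geq0}a_lT^l/l!$ with $a_l\in\Z[X]$, where $X$ is a finite set of variables. These series form a ring. By (\ref{small}), they can be evaluated at $T=t$ and at any \emph{integral point} $\mathbf x$, that is, any tuple of elements of $\C_p$ of absolute value at most $1$.

\begin{defn}
A \emph{type} is a sequence $\Phi=(\varphi_j)_{j\geq0}$ of Hurwitz series in a common finite set of variables. A function $\lambda:\Z\to\C_p$ \emph{has type} $\Phi$ if, for every $u\in\Z$, there are $b,\beta\in\C_p^*$ and an integral point $\mathbf x$ such that
$$\lambda(u+j)=b\,\beta^j\,\varphi_j(\mathbf x,t)\qquad\text{for all }j\geq0 .$$
\end{defn}

A type is a formal object, independent of $p$ and $Q$. Let $\Phi=(\varphi_j)$ and $\Phi'=(\varphi'_j)$ be types, written in disjoint sets of variables, and let $X_1,\dots,X_4$ be further variables. Suppose that $\lambda$ has type $\Phi$ and $\lambda'$ has type $\Phi'$. Then:
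\begin{enumerate}
\item Every translate of $\lambda$ has type $\Phi$.
\item The product $\lambda\lambda'$ has type $(\varphi_j\varphi'_j)$.
\item Every $\C_p$-linear combination of $\lambda$ and $\lambda'$ has type $(X_1X_2^j\varphi_j+X_3X_4^j\varphi'_j)$. To see this, factor out constants $b$ and $\beta$ of large absolute value.
\item For $k\in\Z$, the function $\gamma^k\circ\lambda$ has type $(\varphi_j(X,X_1T))$, because $|\gamma^k(t)/t|=1$.
\end{enumerate}

The next lemma is a variant of a familiar use of Noetherianity to bound zeros in analytic families; compare \cite{dvd,fy}. We need it uniformly in $p$.

\begin{lemma}\label{Zero}
For every type $\Phi$ there are positive integers $N_0$ and $Q_0$ such that, if $Q\geq Q_0$, a function of type $\Phi$ that vanishes at $N_0$ consecutive integers vanishes at all larger integers.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of $\Q[X][[T]]$ generated by the $\varphi_j$. The lowest terms in $T$ of the elements of $I$ generate an ideal of $\Q[X,T]$. Choose $g_1,\dots,g_s\in I$ whose lowest terms $b_iT^{l_i}$ generate this ideal. By truncating coefficients and clearing denominators, we may assume that $b_i\in\Z[X]$ and that each $g_i$ is a $\Z[X,T]$-linear combination of $\varphi_0,\dots,\varphi_{N_0-1}$, for some $N_0$. In particular, each $g_i$ is a Hurwitz series.

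The $\Z$-torsion in the Noetherian ring $\Z[X,T]/(b_1T^{l_1},\dots,b_sT^{l_s})$ is killed by some integer $K\geq1$. Let $|\cdot|$ also denote the $p$-adic Gauss norm on $\Q[X]$. If $aT^l$ is the lowest term of an element of $I$, then scaling $a$ to a primitive integral polynomial shows that
\begin{equation}\label{coef}
a=\sum_{l_i\leq l}c_ib_i,\qquad c_i\in\Q[X],\quad|c_i|\leq|a|/|K| .
\end{equation}
Choose $c\geq1$ with $c\geq l_i+1+(\ell-1)v_\ell(K)$ for all $i$ and all primes $\ell$. Put $\tau=p^{-c/(p-1)}$ and $\|\sum a_lT^l\|_\tau=\sup_l|a_l|\tau^l$. Since $|l!|\geq p^{-l/(p-1)}$, every Hurwitz series has finite norm, and
$$\|g_i-b_iT^{l_i}\|_\tau\leq p^{(l_i+1)/(p-1)}\tau^{l_i+1}\leq|K|\,\tau^{l_i}.$$
Let $\psi\in I$ have lowest term $aT^l$, and take the $c_i$ from (\ref{coef}). Subtracting $\sum c_iT^{l-l_i}g_i$ from $\psi$ removes that term and does not increase $\|\psi\|_\tau$. Starting from $\varphi_j$ and iterating, we obtain
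$$\varphi_j=\sum_ih_{ij}\,g_i,\qquad\|h_{ij}\|_\tau\leq\|\varphi_j\|_\tau\,|K|^{-1}\tau^{-l_i}<\infty .$$
By (\ref{small}) there is a $Q_0$ such that $|t|<\tau$ when $Q\geq Q_0$. These identities can then be evaluated at $(\mathbf x,t)$ for any integral point $\mathbf x$. If $\varphi_0,\dots,\varphi_{N_0-1}$ vanish there, then so do the $g_i$, and hence so do all the $\varphi_j$.
\end{proof}

\begin{prop}\label{Type}
There is a type $\Phi$, depending only on $m$, such that every entry of $j\mapsto\Psi_f(j)$ has type $\Phi$.
\end{prop}

\begin{proof}
On $Y_D$ we have $y^{-1-jq}=y_D^{-jq}w^{-j}y^{-1}$. So each entry in a row belonging to $D$ is a linear combination, with coefficients independent of $j$, of the at most $r^2$ functions
\begin{equation}\label{basic}
j\longmapsto y_D^{-jq}\cdot\bigl(\text{a coefficient of the remainder of }\xi^iw^{-j}\bigr),\qquad0\leq i<r .
\end{equation}
Here the remainder is taken modulo $\nabla_1$, as in Lemma~\ref{Div}. By that lemma it may be computed in the Tate algebra. In view of property~3, it suffices to give (\ref{basic}) a type depending only on $m$, on $\nu=\nu_D$, on $i$, and on which coefficient is taken.

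Factor $h'=\kappa W\Omega$, where $W$ is monic of degree $\nu$ with roots in the unit disc, and $\Omega=\prod(1-\xi/\xi_k)$ with $|\xi_k|>1$. Then $|\kappa|=\|h'\|$. By (\ref{big}), $\nabla_1$ is a non-zero constant multiple of
$$\nabla=W\Omega+t\mu\,(1+Qth)\frac d{d\xi},\qquad\text{with }|\mu|\leq1 .$$

We now perform the reduction universally. Regard $Q$, $\mu$, $u$ and the coefficients of $h$, $W$, $\Omega$ as independent variables, with $W$ monic of degree $\nu$ and $h,\Omega$ of degree at most $m$. Let $R$ be the ring they generate over $\Z$, with the norm of $\Omega$ modulo $W$ inverted. Then $\Omega$ is a unit modulo $W$, so each $G\in R[\xi,1/\Omega]$ is uniquely of the form
$$G=\Pi G+W\Omega\cdot SG,\qquad\Pi G\in R[\xi]_{\deg<\nu},\quad SG\in R[\xi,1/\Omega].$$
Put $\Lambda=\mu(1+QTh)\frac d{d\xi}\circ S$, and consider
\begin{equation}\label{rem}
\sum_{k\geq0}\Pi\,(-T\Lambda)^kG_j,\qquad
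G_j:=\xi^i\sum_{l\geq0}\frac{T^l}{l!}\,h^l\prod_{0\leq k<l}(-u-j-kQ).
\end{equation}
This is a polynomial in $\xi$ whose coefficients have the form $\sum a_lT^l/l!$ with $a_l\in R$. The ring $R$ is a quotient of some $\Z[X]$, so these coefficients lift to Hurwitz series. As $j$ runs over the non-negative integers, each coefficient thus defines a type.

Give the variables their actual values, with $u$ any integer, and put $T=t$. This is an integral point, because $\Omega$ takes unit values at the roots of $W$. The operators $\Pi$ and $S$ become those of Weierstrass division, which have norm at most $1$, and $G_j$ becomes $\xi^iw^{-u-j}$. Since $G=\Pi G+\nabla(SG)-t\Lambda G$ for every $G$, the series (\ref{rem}) converges to the remainder of $\xi^iw^{-u-j}$. Taking $b=y_D^{-uq}$ and $\beta=y_D^{-q}$ completes the proof.
\end{proof}

\subsection{A Propagation Lemma}

\begin{lemma}\label{Prop}
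For every type $\Phi$ and every $d\geq1$ there are integers $L$ and $Q_1$ with the following property. Let $Q\geq Q_1$, let $v\in\C_p^d$, and let $\lambda:\Z\to\C_p^d$ have coordinates of type $\Phi$. If
$$\lambda(j)\cdot\gamma^j(v)=0$$
for $L$ consecutive integers $j$, then this holds for all larger $j$.
\end{lemma}

\begin{proof}
Consider square matrices of size at most $d$ whose entries have the form $\gamma^k\circ\lambda_0$, with $k\in\Z$ and $\lambda_0$ of type $\Phi$. By properties~2--4, their determinants all have one type, depending only on $\Phi$ and $d$. Let $N_0$ and $Q_1$ be given by Lemma~\ref{Zero} for that type, and put $L=(d+2)N_0$.

Let $\theta(j)=\gamma^{-j}(\lambda(j))$. The hypothesis says that $\theta(j)\cdot v=0$ for $j_0-L<j\leq j_0$, for some $j_0$. The $d+2$ subspaces
$$U_l=\text{span}\{\theta(j):j_0-lN_0<j\leq j_0\},\qquad1\leq l\leq d+2,$$
form an increasing chain in $\C_p^d$, so $U_l=U_{l+1}$ for some $l$. Call this subspace $U$. It is orthogonal to $v$, so it is enough to show that $\theta(k)\in U$ for all $k>j_0$. We argue by induction on $k$, and so may assume that $\theta(k-1),\dots,\theta(k-N_0)$ lie in $U$.

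Choose a basis $\theta(j_1),\dots,\theta(j_s)$ of $U$ with $j_0-lN_0<j_i\leq j_0$. We may assume $s<d$. Put $j_{s+1}=k$, and for $z\in\Z$ consider the matrix with the $s+1$ rows
$$\gamma^{-j_i}\bigl(\lambda(j_i+z)\bigr)=\gamma^z\bigl(\theta(j_i+z)\bigr),\qquad1\leq i\leq s+1 .$$
For $-N_0\leq z\leq-1$, all its rows lie in the $s$-dimensional space $\gamma^z(U)$, so its maximal minors vanish. The left-hand expression and property~1 show that these minors, as functions of $z$, are determinants of the kind considered above. They therefore vanish at $z=0$ as well. This says that $\theta(k)\in U$.
\end{proof}

We call an endomorphism of $E$ \emph{triangular} if it does not raise the degree of any polynomial.

\begin{prop}\label{Tri}
If $Q$ is large, then $X_\alpha(j)$ is triangular for all $\alpha\in\Hom_F(V_f,V_g)$ and all $j\geq Q$.
\end{prop}

\begin{proof}
Fix $0\leq i<l\leq r-1$, and let $\chi(j)$ be the coefficient of $x^l$ in $X_\alpha(j)x^i$. By Theorem~\ref{Gal}, $\det\Psi_g(j)\cdot\chi(j)$ is an entry of $\adj(\Psi_g(j))\,\gamma^j(M)\,\Psi_f(j)$. It therefore has the form $\lambda(j)\cdot\gamma^j(v)$, where $v\in\C_p^{r^2}$ lists the entries of $M$. By Proposition~\ref{Type}, the coordinates of $\lambda$ have a type depending only on $m$.

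Suppose that $a=1+jq$ satisfies $l/m<a/n<(l+1)/m$. By (\ref{Hodge}), $\varepsilon_a$ then identifies the polynomials of degree less than $l$ with the holomorphic forms, for both curves. Since $\alpha$ preserves holomorphic forms, $\chi(j)=0$. As $a/n=1/n+j/Q$, this happens for at least $Q/m-1$ consecutive integers $j<Q$. When $Q$ is large, Lemma~\ref{Prop} gives $\chi(j)=0$ for all $j\geq Q$.
\end{proof}

\subsection{A Bound for Homomorphisms}

Proposition~\ref{Tri} is a statement about algebraic de Rham cohomology. We now forget the $p$-adic topology and use the complex one.

\begin{thm}\label{HomThm}
Suppose that $Q$ is large, and let $f$ and $g$ be Morse polynomials of degree $m$. Then $\dim_F\Hom_F(V_f,V_g)$ is at most the number of affine automorphisms $\phi$ for which $g$ is a constant multiple of $f\circ\phi$.
\end{thm}

\begin{proof}
For $P\in E$, divide $fP$ by $f'$:
$$fP=Rf'+A_fP,\qquad A_fP\in E,$$
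and put $B_fP=R'\in E$. Thus $A_f$ is multiplication by $f$ on $E\cong\C[x]/(f')$. Its eigenvalues are the critical values of $f$, so it is invertible and diagonalizable. For $s=a/n$ we have
$$d(R\,y^{n-a})=R'\,y^{n-a}dx+(1-s)Rf'\,y^{-a}dx .$$
Together with $P\,y^{n-a}=fP\,y^{-a}$, this gives
\begin{equation}\label{shift}
\varepsilon_a\circ A_f=\varepsilon_{a-n}\circ\Bigl(1-\frac{B_f}{s-1}\Bigr).
\end{equation}

Take $a=1+kn$, that is, $j=kQ$, with $k\geq1$. Let $\cH_k\subset\End(E)$ be the complex span of the matrices $X_\alpha(kQ)$. The natural map $\Hom_F(V_f,V_g)\otimes_F\C\to\Hom(V_{f,1},V_{g,1})$ is injective, so $\cH_k$ has dimension $d:=\dim_F\Hom_F(V_f,V_g)$. By Proposition~\ref{Tri}, it consists of triangular matrices. By (\ref{shift}), with $s=k+1/n$ and $k\geq2$,
$$\cH_k=A_g\Bigl(1-\frac{B_g}{s-1}\Bigr)^{-1}\cH_{k-1}\Bigl(1-\frac{B_f}{s-1}\Bigr)A_f^{-1}.$$
Put $\Theta(X)=A_gXA_f^{-1}$. Since the Grassmannian is compact, $\cH_k$ converges along some subsequence to a $d$-dimensional space $\cH$. For each fixed $l\geq0$, the spaces $\cH_{k+l}$ then converge to $\Theta^l\cH$. Hence $\mathcal T:=\sum_{l\geq0}\Theta^l\cH$ is a $\Theta$-stable space of triangular matrices, of dimension at least $d$. As $\Theta$ is diagonalizable, $\mathcal T$ is the sum of its eigenspaces.

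Let $0\neq X\in\mathcal T$ satisfy $\Theta X=cX$, so that $A_gX=cXA_f$. Let $z$ be a critical point of $g$. The linear form $P\mapsto(XP)(z)$ is multiplied by $g(z)/c$ under composition with $A_f$. The critical values of $f$ are distinct, so either this form is zero, or there are $\kappa_z\neq0$ and a critical point $z^*$ of $f$ with
\begin{equation}\label{ev}
(XP)(z)=\kappa_zP(z^*)\ \text{ for all }P\in E,\qquad g(z)=c\,f(z^*).
\end{equation}
Since $X$ is triangular, $X(1)$ is a constant. If it were zero, then all $r$ of these forms would vanish, and $X$ would be zero. So $X\mapsto X(1)$ is injective on each eigenspace of $\mathcal T$, and each eigenspace is a line.

Normalize $X(1)=1$. Then (\ref{ev}) holds for every $z$, with $\kappa_z=1$. Since $r\geq2$, we may form $\phi:=X(x)$. It has degree at most $1$ and satisfies $\phi(z)=z^*$. The critical values of $g$ are distinct, so $z\mapsto z^*$ is injective and $\phi$ is not constant. The polynomials $g$ and $f\circ\phi$ thus have the same $r$ critical points, and so $g=c_1\,f\circ\phi+c_2$ for some constants $c_1,c_2$. Comparing with (\ref{ev}) at two critical points gives $c_1=c$ and $c_2=0$.

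Each eigenvalue $c$ of $\Theta$ on $\mathcal T$ therefore yields a $\phi$ with $g=c\,f\circ\phi$, and distinct eigenvalues yield distinct $\phi$. The theorem follows.
\end{proof}

\section{The Main Theorem}

To pass from homomorphisms to Mumford--Tate groups, we must also know that different eigenspaces cannot be tied to one another. This will follow from the Hodge numbers (\ref{Hodge}) and an elementary lemma. In this section $\|x\|$ denotes the distance from a real number $x$ to the nearest integer, and a \emph{unit} is an integer prime to $n$.

\begin{lemma}\label{Sig}
If $n$ is large enough in terms of $m$, then:
\begin{itemize}
\item[(a)] There is a unit $a$ with $d_a=1$.
\item[(b)] Let $u$ be a unit such that $\|a/n\|<1/m\Leftrightarrow\|ua/n\|<1/m$ for all units $a$. Then $u\equiv\pm1\pmod n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a$ be a unit and $j$ an integer. By inclusion-exclusion, among any $H$ consecutive integers $b$ there are at least $H\varphi(n)/n-2^{\omega(n)}$ for which $a+jb$ is a unit. Here $\varphi$ is Euler's function and $\omega(n)$ is the number of primes dividing $n$. Since $2^{\omega(n)}n/\varphi(n)=n^{o(1)}$, for large $n$ every real number lies within $n^{1/4}$ of such a $b$. Taking $j=1$ proves (a).

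For (b), the pigeonhole principle gives integers $i,j$ with $uj\equiv i\pmod n$ and $0<|i|,|j|\leq\sqrt n$. The hypothesis is preserved on replacing $u$ by $-u$ or by its inverse, so we may assume $0<i\leq j$. Put $\kappa=i/j$ and $\eta=n^{-1/4}$, and for a unit $a$ put $\theta_a=(u-\kappa)a/n$. The points
$$\Bigl(\frac{a+jb}n,\ \frac{ua+ib}n\Bigr),\qquad a+jb\text{ a unit},$$
lie on the line $\{(x,\theta_a+\kappa x)\}$, and come within $\eta$ of each of its points in both coordinates. Since $ua+ib\equiv u(a+jb)$, the hypothesis gives, for all real $x$,
\begin{align}
\|x\|<1/m-\eta\ &\Longrightarrow\ \|\theta_a+\kappa x\|<1/m+\eta,\label{i1}\\
\|\theta_a+\kappa x\|<1/m-\eta\ &\Longrightarrow\ \|x\|<1/m+\eta.\label{i2}
\end{align}
Because $1/m+\eta<1/2$, it follows from (\ref{i2}) that the interval with center $-\theta_a/\kappa$ and radius $(1/m-\eta)/\kappa$ lies inside an interval of radius $1/m+\eta$ centered at an integer. Hence $1-\kappa\leq2m\eta$. If $\kappa<1$, the numbers $\theta_a+\kappa x$ with $x\in\Z$ are then $2m\eta$-dense modulo $1$, contrary to (\ref{i1}). So $\kappa=1$, and the same inclusion of intervals gives $\|\theta_a\|\leq2\eta$ for every unit $a$. All conjugates of the algebraic integer $\zeta^{u-1}-1$ thus have complex absolute value less than $1$. It is therefore zero.
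\end{proof}

We shall also use a result of Serre \cite[Proposition 5]{se}: a connected reductive subgroup of $\GL_r(\C)$ that acts irreducibly on $\C^r$ and contains all the matrices $\mathrm{diag}(z,1,\dots,1)$ is the whole of $\GL_r(\C)$. Its application to Mumford--Tate groups follows Ribet \cite{ri}; see also \cite{xz,xue}.

\begin{mainthm}
For every $m\geq3$ there is a constant $c(m)$ with the following property. Suppose that $n$ is divisible by a square larger than $c(m)$. Let $N\geq1$, and let $f_1,\dots,f_N\in\cP$ be pairwise inequivalent. Then $(f_1,\dots,f_N)$ is a Hodge generic point of $\cP^N$, and the Mumford--Tate group of $J_{f_1}\times\dots\times J_{f_N}$ has derived group
$$\prod_{i=1}^N\Res_{F^+/\Q}\SU(V_{f_i}).$$
In particular, for all $f,g\in\cP$ we have $\End(J_f)=\Z[\zeta]$, and $J_f$ is isogenous to $J_g$ only if $f\sim g$.
\end{mainthm}

\begin{proof}
Choose an integer $Q_2$, depending only on $m$, such that Theorem~\ref{HomThm} holds for $Q\geq Q_2$ and Lemma~\ref{Sig} holds for $n\geq Q_2$. Put $c(m)=(Q_2!)^2$. An integer larger than $Q_2!$ is divisible by a prime power $Q>Q_2$, so both results apply to $n$.

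Write $V_i=V_{f_i}$ and $V_{i,a}=V_{f_i,a}$. Let $G$ be the Mumford--Tate group of $\bigoplus V_i$, and $\fs$ the Lie algebra of the derived group of $G_\C$. The group $G$ is connected and reductive, it acts on each $V_{i,a}$, and
$$\Hom_{G_\C}(V_{i,a},V_{k,a})=\Hom_F(V_i,V_k)\otimes_{F,\,\zeta\mapsto\zeta^a}\C .$$
By Theorem~\ref{HomThm}, this space has dimension $1$ if $i=k$, and is zero otherwise. In particular, each $V_{i,a}$ is irreducible.

Take $a$ with $d_a=1$. Serre's result, applied to the Hodge cocharacter, shows that $G_\C$ maps onto $\GL(V_{i,a})$. Since $G$ is defined over $\Q$, conjugating by automorphisms of $\C$ gives the same conclusion for every unit $a$. Thus $\fs$ acts on $V_{i,a}$ through a single simple ideal $\fs_{i,a}$, which maps isomorphically onto $\mathfrak{sl}(V_{i,a})$. The polarization makes $V_{i,-a}$ dual to $V_{i,a}$ as an $\fs$-module, so $\fs_{i,-a}=\fs_{i,a}$. We claim that there are no other coincidences among these ideals.

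Suppose that $\fs_{i,a}=\fs_{k,b}$. By conjugation, $\fs_{i,ca}=\fs_{k,cb}$ for all units $c$. The component of the Hodge cocharacter in $\fs_{i,a}$ is zero exactly when $V_{i,a}$ has a single Hodge type. By (\ref{Hodge}), this happens exactly when $\|a/n\|<1/m$. Lemma~\ref{Sig}(b) therefore gives $b\equiv\pm a$, and we may assume $b=a$. Conjugating again, we may also assume $d_a=1$.

As an $\fs$-module, $V_{k,a}$ is isomorphic to $V_{i,a}$ or to its dual. For $r=2$ these are the same. For $r\geq3$ the dual is excluded, because the component of the Hodge cocharacter in $\fs$ has eigenvalues $1-\frac1r,-\frac1r,\dots,-\frac1r$ on both spaces. So $V_{k,a}\cong V_{i,a}$ as $\fs$-modules. Next, $\bigwedge_F^rV_i$ and $\bigwedge_F^rV_k$ are one-dimensional over $F$ and have the same Hodge types, by (\ref{Hodge}). Any $F$-linear isomorphism between them is thus an isomorphism of Hodge structures. It follows that the center of $\mathrm{Lie}(G_\C)$, which acts by scalars on $V_{i,a}$ and on $V_{k,a}$, acts by the same scalars on both. Hence $V_{k,a}\cong V_{i,a}$ as $G_\C$-modules, and so $i=k$. This proves the claim.

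Consequently $\fs=\bigoplus_i\bigoplus_{\pm a}\mathfrak{sl}(V_{i,a})$. The derived group of $G$ is contained in $\prod_i\Res_{F^+/\Q}\SU(V_i)$, so it is equal to that group.

Now let $G'\supset G$ be the generic Mumford--Tate group on $\cP^N$, transported to our fiber. It acts $F$-linearly on each $V_i$, and preserves the polarizations up to a common scalar. Consider its action on
$$W=\Q(1)\oplus\bigoplus_i\textstyle\bigwedge_F^rV_i .$$
The kernel lies in $\prod_i\Res_{F^+/\Q}\SU(V_i)$, and hence in $G$. The Hodge structure on $W$ is locally constant on $\cP^N$, so $G$ and $G'$ have the same image in $\GL(W)$, namely the Mumford--Tate group of $W$. Therefore $G=G'$.

Finally, take $N=1$. If $V_{f,a}\cong V_{f,b}$ as $G_\C$-modules, then $b\equiv\pm a$. The case $b\equiv-a$ would give $V_{f,1}\cong V_{f,-1}$ by conjugation, which is impossible since $d_1=0$ and $d_{n-1}=r$. Hence $\End(J_f)\otimes\Q=F$, and $\End(J_f)$ is the maximal order $\Z[\zeta]$. Taking $N=2$, the claim shows that $\Hom(J_f,J_g)=0$ when $f\not\sim g$.
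\end{proof}

\begin{proof}[Proof of Theorem~\ref{ZPThm}]
Let $\mathbf f\in\cP^N$, and let $\pi$ be the partition of its coordinates into equivalence classes, with $k$ blocks. Then $\iota(\Delta_\pi)$ is the image of the irreducible variety $\cP^k$, with coordinates repeated according to $\pi$. By Theorem~\ref{Main}, $\iota(\mathbf f)$ is the image of a Hodge generic point of $\cP^k$. So every special subvariety containing $\iota(\mathbf f)$ contains $\iota(\Delta_\pi)$. This proves (a).

For (b), let $Y$ be the closure of $\iota(Y')$, with $Y'\subset\cP^N$ irreducible. Equivalence is a constructible relation, so the partition $\pi$ is constant on a dense open subset $U$ of $Y'$. By the previous paragraph, any special subvariety that meets $\iota(U)$ contains $\iota(U)$, and hence contains $Y$. Since $\iota(U)$ contains a dense open subset of $Y$, the result follows.
\end{proof}

\begin{cor}
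Let $n$ be as in Theorem~\ref{Main}, with $n\not\equiv2\pmod4$, and let $f,g\in\cP$. If $\Jac(C_f)$ and $\Jac(C_g)$ are isogenous, then $f\sim g$. In particular, if $f$ and $g$ have coefficients in a number field $k$, and $C_f$ and $C_g$ have the same number of points over the residue fields of almost all primes of $k$, then $f\sim g$.
\end{cor}

\begin{proof}
Up to isogeny, $\Jac(C_g)$ is the product, over the divisors $d$ of $n$, of the parts on which $\delta$ satisfies the $d$-th cyclotomic polynomial. The part indexed by $d$ has dimension at most $r\varphi(d)/2$. Since $n\not\equiv2\pmod 4$, we have $\varphi(d)<\varphi(n)$ for $d<n$. The simple Abelian variety $J_f$, of dimension $r\varphi(n)/2$, must therefore be isogenous to $J_g$, and Theorem~\ref{Main} applies. For the last statement, the two Jacobians have the same Frobenius traces at almost all primes. They are therefore isogenous, by the Chebotarev density theorem and the semisimplicity and isogeny theorems of Faltings \cite{fa}.
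\end{proof}

\end{document}
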